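\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\title{Hilbert's Fifth Problem for Groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\AsCo}{\mathcal{AC}}
\newcommand{\tto}{\rightrightarrows}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Int}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

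\begin{abstract}
We solve Hilbert's fifth problem for second countable, locally compact, Hausdorff groupoids with open target map. First, we prove that every such groupoid carries a Haar system. Next, we show that it acts properly, with arbitrarily small stabilizers, on a continuous family of Riemannian manifolds. This extends the Gleason--Yamabe theorem, and gives a short new proof of it for groups. Last, we deduce our main result: the groupoid is Morita equivalent to a groupoid with smooth fibers if and only if it has no small subgroups. For the Weinstein groupoid of a Lie algebroid, having no small subgroups is the same as integrability.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

There are two classical ways of recognizing a Lie group. One starts from a multiplication which is smooth but only locally defined, and asks if it can be made global. The other starts from a multiplication which is global but only continuous, and asks if it can be made smooth. For groupoids, the first question was answered by Fernandes and Michiels \cite{FM}. In this paper we answer the second one.

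For groups, the second question is Hilbert's fifth problem. It was solved by Gleason \cite{Gleason}, Montgomery and Zippin \cite{MZ} and Yamabe \cite{Yamabe}: a locally compact group is a Lie group precisely when it has \emph{no small subgroups}, i.e., when some neighborhood of the unit contains no non-trivial subgroup. Goldbring \cite{Goldbring} later treated local groups, and we refer to \cite{Tao} for an account of the theory. For groupoids, Ra\'zny \cite{Razny} has obtained results in the transitive case.

The same condition is hidden in the integrability problem. In \cite{FM} one attaches to a local Lie groupoid $G$ a topological groupoid $\AsCo(G)$, its associative completion. This is shown to be smooth exactly when the associators of $G$ are uniformly discrete. After shrinking $G$, the completion becomes the Weinstein groupoid $\G(A)$ of its Lie algebroid, and the associators become the monodromy of Crainic and Fernandes \cite{CF}. Now a small monodromy element closes up a one-parameter subgroup into a small circle, and we will see that $A$ is integrable if and only if $\G(A)$ has no small subgroups. One is led to ask whether small subgroups are the only obstruction to smoothness for groupoids which do not come from any smooth data.

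Some care is needed in asking this. Any space can be the space of units of a groupoid, so one can only hope for smoothness along the fibers of the target map. Groupoids which are smooth in this sense are the \emph{continuous family groupoids} of Paterson \cite{Paterson}. Also, the fibers of a pair groupoid are arbitrary spaces, so one can only hope for smoothness up to Morita equivalence. Our main result says that these are the only concessions to be made. Here and below, a \emph{locally compact groupoid} is second countable and Hausdorff, and its source and target maps are open.

\begin{theorem}[Hilbert's fifth problem for groupoids]
\label{thm:main}
A locally compact groupoid is Morita equivalent to a continuous family groupoid if and only if it has no small subgroups.
\end{theorem}

In particular, up to Morita equivalence, such a groupoid has the longitudinal pseudodifferential calculus of \cite{Paterson,LMN}. We will also see that near a unit $x$ the smooth fibers can be taken to have the dimension of the isotropy group at $x$.

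The classical solution begins with Haar measure, and for groupoids already this step was missing. Openness of the target map is necessary for the existence of a Haar system \cite{Seda}. It is sufficient for bundles of groups \cite{Renault}, and existence is preserved by Morita equivalence \cite{Williams}. Whether openness is always sufficient is asked in \cite{Williams}, and Deitmar \cite{Deitmar} showed that it is not if one drops second countability. We prove:

\begin{theorem}[Existence of Haar systems]
\label{thm:haar}
Every locally compact groupoid has a Haar system.
\end{theorem}

Hence the usual assumption of a Haar system in the theory of groupoid C*-algebras is, in the second countable Hausdorff case, just the assumption that the target map is open.

The remaining steps of the classical solution study powers of elements and one-parameter subgroups. In a groupoid these only see the isotropy groups, one at a time, so we need a different method. It applies whether or not there are small subgroups:

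\begin{theorem}[Gleason--Yamabe theorem for groupoids]
\label{thm:GY}
Let $\G\tto M$ be a locally compact groupoid and let $W\subset\G$ be a neighborhood of a unit $x_0$. There is a continuous family of Riemannian manifolds $N\to M$, with non-empty fiber over $x_0$, on which $\G$ acts smoothly, properly and by isometries, and such that every stabilizer is conjugate to a subgroup contained in $W$.
\end{theorem}

The idea is to write down a non-linear integral equation $v=R(v)$ in the regular representation, which is invariant under $\G$. A maximization argument produces a non-zero solution over $x_0$. Since $R$ has compact derivative, the equation reduces to finite dimensions, and we carry out the reduction without making any choice that breaks the symmetry. The result is the family $N$. No case of Hilbert's fifth problem is used, so for a group this is a proof of the Gleason--Yamabe theorem. We have not seen it elsewhere.

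Several ingredients are borrowed. The covering functionals of Section~\ref{sec:haar} are those of Haar and Weil \cite{Weil}, with weights added, and the passage from almost invariant to invariant objects by repeated averaging is in the spirit of \cite{GKR}. That invariant sets of compact maps are finite dimensional is a principle from dynamics \cite{MalletParet}. An equation of the form \eqref{eq:Psi} is used in \cite{FMN} to fit a manifold to a cloud of points.

Hilbert's own hypothesis was that the group be locally Euclidean. Combining Theorem~\ref{thm:main} with the recent solution of the Hilbert--Smith conjecture in the preprint \cite{HS}, which is used nowhere else in the paper, we obtain:

\begin{corollary}
\label{cor:euclidean}
A locally compact groupoid whose target map is a topological submersion is Morita equivalent to a continuous family groupoid.
\end{corollary}

We deal only with global groupoids, and we do not address the groupoid version of Goldbring's theorem.
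\medskip

Here is the plan of the paper. Section~\ref{sec:prelim} collects the definitions and proves the easy half of Theorem~\ref{thm:main}, and Section~\ref{sec:examples} gives three examples. Haar systems are constructed in Section~\ref{sec:haar}. Section~\ref{sec:GY}, which uses only the statement of Theorem~\ref{thm:haar}, contains the proof of Theorem~\ref{thm:GY}. In Section~\ref{sec:smooth} we complete the proof of Theorem~\ref{thm:main} and derive its consequences. Section~\ref{sec:integrability} returns to the integrability of Lie algebroids.
\medskip

{\bf Notations and Conventions.}
For a groupoid $\G\tto M$ with source $s$ and target $t$, the product $gh$ is defined when $s(g)=t(h)$, and we identify $M$ with the set of units. We write $\G^x=t^{-1}(x)$, and $\G_x$ is the isotropy group at $x$. A subgroup of $\G$ is a subgroup of some $\G_x$. Functions are real valued, and $C_c^+$ denotes the non-negative elements of $C_c$. If $g\in\G$ and $f$ is a function on $\G$, or on $\G^{s(g)}$, its translate is the function $f_g(h)=f(g^{-1}h)$ on $\G^{t(g)}$.

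\section{Locally compact groupoids}
\label{sec:prelim}

In this section we fix a locally compact groupoid $\G\tto M$ and set up the language used later.

\subsection{Topological preliminaries}

We will use the following three facts repeatedly.
\begin{enumerate}
\item[(O)] If $x_n\to x$ and $g\in\G^x$, there are $g_n\in\G^{x_n}$ with $g_n\to g$. This expresses that $t$ is open.
\item[(T)] Let $f\in C_c^+(\G)$ and let $C\subset\G$ be compact. The translates $f_g$, $g\in C$, extend to functions in $C_c^+(\G)$ which are supported in a fixed compact set and depend continuously on $g$ in the sup norm. This is Tietze's theorem on $C\times\G$.
\item[(U)] Given $f\in C_c(\G)$ and $\eta>0$, there is a neighborhood $V$ of $M$ such that $|f(gv)-f(g)|<\eta$ whenever $v\in V$. Indeed, the set of $v$ for which this fails for some $g$ is closed and misses $M$.
\end{enumerate}

We call a closed subset of $\G$ \emph{proper} if $s$ and $t$ restrict to proper maps on it. A product of proper sets is proper. Using a locally finite cover of $M$ by relatively compact sets, one sees that each proper set has a proper neighborhood which is invariant under inversion. So each proper set lies in $\{k=1\}$ for some continuous $k:\G\to[0,1]$ which has proper support and is \emph{symmetric}, i.e., $k(g^{-1})=k(g)$.

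\subsection{Systems of measures}

All measures are positive Radon measures, and convergence is tested on $C_c(\G)$. A sequence of measures which is bounded on each compact set has a convergent subsequence. If $\mu$ is a measure on $\G^{s(g)}$, then $g\mu$ denotes its image under left multiplication by $g$.

\begin{lemma}
\label{lem:conv}
Let $x_n\to x$ and let $\mu_n$ be measures on $\G^{x_n}$ converging to $\mu$. Let $f_n\in C_c(\G^{x_n})$ and $f\in C_c(\G^x)$ be supported in a fixed compact set, and assume that $f_n(h_n)\to f(h)$ whenever $h_n\in\G^{x_n}$ converge to $h$. Then $\mu_n(f_n)\to\mu(f)$.
\end{lemma}

\begin{proof}
Extend $f$ to $\tilde f\in C_c(\G)$. By compactness and (O), the supremum of $|f_n-\tilde f|$ over $\G^{x_n}$ tends to zero, while $\mu_n(\tilde f)\to\mu(f)$.
\end{proof}

In particular, $g_n\to g$ and $\mu_n\to\mu$ imply $g_n\mu_n\to g\mu$.

\begin{definition}
A \emph{system} $\nu$ is a family of measures $\nu^x$ on $\G^x$, $x\in M$, such that $\nu(f):x\mapsto\nu^x(f)$ is continuous for all $f\in C_c(\G)$. We abbreviate $g\nu^{s(g)}$ to $g\nu$. The system is \emph{invariant} if $g\nu=\nu^{t(g)}$ for all $g$, and it is \emph{full} if each $\nu^x$ has support $\G^x$. A \emph{Haar system} is a full invariant system.
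\end{definition}

By a theorem of Blanchard (\cite[Th\'eor\`eme 3.3]{Blanchard}, see also \cite{Williams}), the fibers of any continuous open surjection between second countable locally compact Hausdorff spaces carry a continuous family of measures of full support. So full systems always exist, and the problem is invariance.

\subsection{Continuous families of manifolds}

A map which depends on a parameter in a topological space and on a variable in a Banach space is of class $C^{0,\infty}$ if it is smooth in the variable, and all these derivatives are jointly continuous. The inverse and implicit function theorems hold in this class.

\begin{definition}
A \emph{continuous family of manifolds} is a map $q:N\to M$, with $N$ second countable and Hausdorff, together with an atlas of homeomorphisms $(q,\xi)$ from open subsets of $N$ onto open subsets of $M\times\R^d$, whose transition maps are $C^{0,\infty}$. A continuous action of $\G$ on $N$ is \emph{smooth} if, in charts, $(g,n)\mapsto gn$ is $C^{0,\infty}$ with parameter $g$. We call $\G$ a \emph{continuous family groupoid} if $t:\G\to M$ is a continuous family of manifolds on which left multiplication is a smooth action.
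\end{definition}

We write $N^x=q^{-1}(x)$. The map $q$ is open, but it need not be onto, and we allow $d$ to depend on the chart. A Riemannian metric on the family is a metric on each $N^x$, of class $C^{0,\infty}$ in charts.

Recall from \cite{MRW} that a \emph{Morita equivalence} between $\G$ and $\HH$ is a locally compact space with commuting free and proper actions of the two groupoids, whose moment maps are open and identify the units of each groupoid with the orbit space of the other. If $\G$ acts freely and properly on $N$ along an open surjection $q$, then $N$ is a Morita equivalence between $\G$ and the \emph{gauge groupoid}
\[ (N\times_M N)/\G\tto N/\G,\qquad [n_2,n_1]\,[n_1,n_0]=[n_2,n_0]. \]
This is a locally compact groupoid, and the quotient maps are open.

\subsection{Small subgroups}

\begin{definition}
A topological groupoid has \emph{no small subgroups} if every unit has a neighborhood which contains no non-trivial subgroup.
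\end{definition}

The ``only if'' part of Theorem~\ref{thm:main} is contained in the following:

\begin{proposition}
\label{prop:easy}
A continuous family groupoid has no small subgroups, and this property is preserved by Morita equivalence.
\end{proposition}

\begin{proof}
Take a chart $(t,\xi)$ around a unit $x$, with $\xi=0$ on the units. As $g\to x$, the derivative of left multiplication by $g$ tends to the identity, uniformly on a fixed small ball. So for $g$ in an isotropy group and near $x$,
\[ |\xi(g^2)-2\xi(g)|\le\tfrac12|\xi(g)|. \]
Hence $\xi$ vanishes on any subgroup lying close enough to $x$, and such a subgroup is trivial.

Now let $P$ be a Morita equivalence between $\G$ and $\HH$, and let $S_n\subset\G_{x_n}$ be non-trivial subgroups shrinking to a unit $x$. Choose $p_n\to p$ in $P$ lying over $x_n\to x$. The equation $gp_n=p_nh$ identifies $S_n$ with a subgroup of $\HH$. These subgroups shrink to a unit, because $\HH$ acts freely and properly.
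\end{proof}

\section{Non-smooth groupoids}
\label{sec:examples}

We look at some examples which explain the form of Theorem~\ref{thm:main}.

\begin{example}[Morita equivalence is needed]
Let $M$ be a topological manifold with no smooth structure \cite{Kervaire}. The pair groupoid $M\times M$ is locally Euclidean and has trivial isotropy, but its fibers cannot be smoothed. It is Morita equivalent to a point.
\end{example}

\begin{example}[Jumping dimension]
Consider the bundle of groups over $[0,1]$ with fiber $y\Z$ over $y>0$ and fiber $\R$ over $0$, topologized as a subset of $N=[0,1]\times\R$. It is a locally compact groupoid with no small subgroups, and its fibers are manifolds which do not form a continuous family. It acts freely and properly on $N$ by translations. The gauge groupoid is the action groupoid of a flow on the disk, which fixes the center and rotates the circle of radius $y$ with period $y$. This is a continuous family groupoid.
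\end{example}

\begin{example}[Lie isotropy is not enough]
The set $\{(y,\pm y):0\le y\le1\}$ is a bundle of groups over $[0,1]$, with fiber $\Z/2$ over $y>0$ and trivial fiber over $0$. All isotropy groups are finite, but they shrink to a unit. So this groupoid is not Morita equivalent to a continuous family groupoid.
\end{example}

\section{Existence of Haar systems}
\label{sec:haar}

In this section we prove Theorem~\ref{thm:haar}. We first construct functionals which are invariant and continuous, but only almost additive. We replace them by systems which are almost invariant, and then we average repeatedly to reach an invariant system.

\subsection{Covering functionals}

Let $\varphi:\G\to[0,1]$ be continuous, equal to $1$ on $M$, with proper support $V$. Let $w:M\to(0,\infty)$ be a continuous \emph{weight}. A \emph{cover} of $f\in C_c(\G^x)$ is a compactly supported measure $\sigma$ on $\G^x$ such that $f\le\int\varphi_g\,\d\sigma(g)$. We set
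\[ p_x(f)=\inf\left\{\int w(s(g))\,\d\sigma(g)\ :\ \sigma\text{ is a cover of }f\right\}. \]
Covers exist by compactness, and only their part on $\supp(f)V^{-1}$ is relevant. Clearly $p_x$ is sublinear and monotone, it vanishes on non-positive functions, and it is invariant:
\[ p_{t(g)}(f_g)=p_{s(g)}(f). \]
For a function $f$ on $\G$ we write $p_x(f)$ for the value on its restriction to $\G^x$.

\begin{lemma}
\label{lem:cover}
\begin{enumerate}[(a)]
\item If $f\in C_c(\G)$, then $x\mapsto p_x(f)$ is continuous.
\item Let $f_0,\dots,f_r\in C_c^+(\G)$, with $f_0=1$ on the supports of $f_1,\dots,f_r$, and let $\delta>0$. If $V$ is small enough, then for all $w$ and all $x$:
\[ \sum_{i=1}^r p_x(f_i)\le(1+\delta)\Big(p_x\Big(\sum_{i=1}^r f_i\Big)+\delta\,p_x(f_0)\Big). \]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x_n\to x$ and take a cover of $f$ on $\G^x$. At an arbitrarily small extra cost, we can make the covering inequality strict on $\supp f\cap\G^x$, and then make the cover finitely supported. Move its atoms to $\G^{x_n}$ using (O). By compactness of $\supp f$, the result covers $f$ for large $n$. Hence $\limsup p_{x_n}(f)\le p_x(f)$.

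Conversely, take almost optimal covers $\sigma_n$ on $\G^{x_n}$, supported in the compact set $\supp(f)V^{-1}$. Their masses are bounded, since $w>0$. If $\sigma$ is the limit of a subsequence, then $\sigma$ covers $f$ on $\G^x$, by (O) and Lemma~\ref{lem:conv}. Hence $p_x(f)\le\liminf p_{x_n}(f)$.

(b) Let $f=f_1+\dots+f_r+\delta f_0$ and $u_i=f_i/f\in C_c^+(\G)$. By (U), for small $V$ we have $|u_i(gv)-u_i(g)|<\delta/r$ for $v\in V$. Then, if $\sigma$ covers $f$, the measure $(u_i+\delta/r)\sigma$ covers $f_i$. The sum of these $r$ measures is at most $(1+\delta)\sigma$.
\end{proof}

\subsection{Choosing the weights}

As $V$ shrinks, $p_x$ may blow up at very different rates at different points, even along one orbit. We use the weight to correct this. Fix, once and for all, a proper neighborhood $W=W^{-1}$ of $M$, and symmetric continuous functions $k_0,k_1,k:\G\to[0,1]$ with proper supports, such that
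\[ k_0|_M=1,\qquad \supp k_0\subset W,\qquad k_1|_{W^3}=1,\qquad k|_{W\cdot\supp k_1}=1. \]
It follows that on $\G^{t(g)}$:
\begin{equation}
\label{eq:scales}
k_0\le(k_1)_g\quad\text{if }g\in W^2,\qquad\qquad (k_1)_g\le k\quad\text{if }g\in W.
\end{equation}

\begin{lemma}
\label{lem:weights}
There are constants $B(f)$, $f\in C_c^+(\G)$, with the following property. For every $\varphi$ with $V\subset W$ and every compact $D\subset M$, there is a weight for which
\[ p_x(f)\le B(f)\quad\text{for all $x$ and $f$},\qquad p_x(k)\ge1\quad\text{for }x\in D. \]
\end{lemma}

\begin{proof}
We define increasing weights $w_0,w_1,\dots$, and we denote the corresponding functionals by $p^j$. Note that $p^j_x(k_0)$ depends only on the values of $w_j$ on $s(W^2\cap\G^x)$. Since $W^2$ is proper, we can choose $w_0$ so small that $p^0_x(k_0)\le1$ for all $x$. Let $\theta:[0,\infty)\to[1,2]$ be continuous, equal to $2$ on $[0,1]$ and to $1$ on $[2,\infty)$, and set
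\[ w_{j+1}(y)=w_j(y)\,\theta\big(p^j_y(k_1)\big). \]
This is continuous by Lemma~\ref{lem:cover}, and $p^j\le p^{j+1}\le2p^j$.

\emph{Step 1: the upper bound.} We show by induction that $p^j_x(k_0)\le4$. If $w_{j+1}=w_j$ on $s(W^2\cap\G^x)$, then $p^{j+1}_x(k_0)=p^j_x(k_0)$. If not, there is $g\in W^2\cap\G^x$ with $p^j_{s(g)}(k_1)<2$. Then $p^j_x(k_0)<2$, by \eqref{eq:scales} and invariance, so $p^{j+1}_x(k_0)<4$.

Given $f$, cover $\supp f$ by finitely many open sets $O_1,\dots,O_r$ such that $k_0>1/2$ on $O_i^{-1}O_i$. On each fiber, $f$ is bounded by $2\|f\|_\infty$ times a sum of at most $r$ translates of $k_0$. So $p^j_x(f)\le B(f):=8r\|f\|_\infty$.

\emph{Step 2: the lower bound.} Suppose that $x\in D$ and $p^j_x(k)<1$. By \eqref{eq:scales}, we have $p^i_{s(g)}(k_1)<1$ for all $i\le j$ and all $g\in W\cap\G^x$. So $w_j=2^jw_0$ on $s(W\cap\G^x)$. Evaluating at the unit $x$, we see that any cover of $k$ gives mass at least $1$ to $W\cap\G^x$. Therefore
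\[ 1>p^j_x(k)\ge2^j\min\{w_0(s(g)):g\in W,\ t(g)\in D\}. \]
This is impossible if $j$ is large, and for such $j$ we take $w=w_j$.
\end{proof}

\subsection{Almost invariant systems}

Fix finite sets $\F_1\subset\F_2\subset\cdots\subset C_c^+(\G)$ such that each $f\in C_c^+(\G)$ is a uniform limit of elements of $\F=\bigcup\F_n$ supported in a fixed compact set. Each compact set lies in $\{f>1/2\}$ for some $f\in\F$. So a sequence of systems which is uniformly bounded on each $f\in\F$ is uniformly bounded on each $f\in C_c(\G)$.

\begin{definition}
A sequence of systems $(\nu_n)$ is \emph{almost invariant} if, for each $f\in C_c^+(\G)$, the numbers $\nu_n^x(f)$ are bounded and
\[ (g\nu_n)(f)-\nu_n^{t(g)}(f)\to0 \]
uniformly for $g$ in compact sets.
\end{definition}

\begin{proposition}
\label{prop:almost}
There is an almost invariant sequence $(m_n)$ such that
\[ \liminf_{n\to\infty}\ \inf_{x\in D}m_n^x(k)\ge1\quad\text{for every compact }D\subset M. \]
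\end{proposition}

\begin{proof}
Exhaust $M$ by compact sets $D_n$. By Lemmas~\ref{lem:cover} and~\ref{lem:weights}, there are covering functionals $p^n$, bounded by $B$, with $p^n_x(k)\ge1$ on $D_n$, and such that
\[ \sum_{f\in\F_n}p^n_x(f)\le p^n_x\Big(\sum_{f\in\F_n}f\Big)+\frac1n\qquad(x\in M). \]
Fix $x$. The Hahn--Banach theorem gives a linear functional $\mu\le p^n_x$ on $C_c(\G^x)$ which agrees with $p^n_x$ on $\sum_{f\in\F_n}f$. It is a positive measure, and $|\mu(f)-p^n_x(f)|\le1/n$ for all $f\in\F_n$.

Let $\nu$ be a full system. The measures $u\nu^x$, with $u\in C_c^+(\G)$, are dense among the measures on $\G^x$. So for some $u$ the inequalities
\[ |\nu^y(uf)-p^n_y(f)|<2/n\qquad(f\in\F_n) \]
hold at $y=x$, and hence for $y$ near $x$. A partition of unity on $M$ then yields a system $m_n$ with $|m_n^y(f)-p^n_y(f)|<2/n$ for all $y\in M$ and $f\in\F_n$.

The sequence $(m_n)$ is uniformly bounded on each test function. By density of $\F$, we get $\sup_y|m_n^y(f)-p^n_y(f)|\to0$ for every $f\in C_c^+(\G)$, and this is uniform on compact families of functions with support in a fixed compact set. By (T), this applies to the translates $f_{g^{-1}}$, with $g$ in a compact set. Since
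\[ (gm_n)(f)=m_n^{s(g)}(f_{g^{-1}}),\qquad p^n_{s(g)}(f_{g^{-1}})=p^n_{t(g)}(f), \]
the sequence is almost invariant. The lower bound is inherited from $p^n$.
\end{proof}

\subsection{Averaging}

Given a system $\nu$ and a measure $\mu$ on $\G^x$, we define a new measure $\Theta_\nu(\mu)$ on $\G^x$ by
\[ \Theta_\nu(\mu)(f)=\int(g\nu)\Big(\frac{k_gf}{K_\mu}\Big)\,\d\mu(g),\qquad K_\mu(h)=\max\Big\{\frac12,\int k_g(h)\,\d\mu(g)\Big\}. \]
The integrand has compact support, because $\supp k$ is proper. Applying Lemma~\ref{lem:conv} to each of the three integrals, we see that $\Theta_\nu(\mu)$ is continuous in $(x,\mu)$. So $\Theta_\nu$ takes systems to systems. A change of variables gives
\[ \gamma\,\Theta_\nu(\mu)=\Theta_\nu(\gamma\mu)\qquad(s(\gamma)=x). \]

\begin{lemma}
\label{lem:average}
Let $(m_n)$ be as in Proposition~\ref{prop:almost}.
\begin{enumerate}[(a)]
\item For any system $\nu$, the sequence $(\Theta_\nu(m_n))$ is almost invariant.
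\item For any almost invariant sequence $(\nu_n)$ and any $f\in C_c(\G)$,
\[ \lim_{n\to\infty}\ \sup_{l\ge n}\big\|\Theta_{\nu_n}(m_l)(f)-\nu_n(f)\big\|_\infty=0. \]
\end{enumerate}
\end{lemma}

\begin{proof}
We pass to subsequences without further mention.

(a) For $x$ in a compact set the measures $m_n^x$ form a relatively compact family, so boundedness follows from the continuity of $\Theta_\nu$. Let $g_n\to g$ and $m_n^{s(g_n)}\to\mu$. Then both $g_nm_n$ and $m_n^{t(g_n)}$ converge to $g\mu$. So both $g_n\Theta_\nu(m_n)=\Theta_\nu(g_nm_n)$ and $\Theta_\nu(m_n^{t(g_n)})$ converge to $\Theta_\nu(g\mu)$.

(b) Only points of the compact set $t(\supp f)$ matter. So let $x_n\to x$ and $l_n\ge n$, and assume that $m_{l_n}^{x_n}\to\mu$ and $\nu_n^{x_n}\to\alpha$. Given $h\in\G^x$, choose $h_n\in\G^{x_n}$ converging to $h$. Since $k$ is symmetric and $(m_n)$ is almost invariant,
\[ \int k_g(h)\,\d\mu(g)=\lim\,(h_n^{-1}m_{l_n})(k)=\lim m_{l_n}^{s(h_n)}(k)\ge1. \]
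Hence $K_\mu(h)=\int k_g(h)\,\d\mu(g)$. Also $g_n\nu_n\to\alpha$ for every convergent sequence $g_n\in\G^{x_n}$. By Lemma~\ref{lem:conv} and Fubini's theorem,
\[ \Theta_{\nu_n}(m_{l_n}^{x_n})(f)\to\int\alpha\Big(\frac{k_gf}{K_\mu}\Big)\,\d\mu(g)=\alpha(f)=\lim\nu_n^{x_n}(f).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:haar}]
Fix a compact set $D\subset M$ and a function $k_D\in C_c^+(\G)$ which agrees with $k$ on $t^{-1}(D)$. Exhaust $\G$ by compact sets $C_j$. We define systems
\[ \lambda_1=m_{n_1},\qquad\lambda_{j+1}=\Theta_{\lambda_j}(m_{n_{j+1}}), \]
choosing $n_1\le n_2\le\cdots$ one at a time. By Lemma~\ref{lem:average}(a), $\lambda_j$ is the $n_j$-th term of an almost invariant sequence which does not depend on $n_j$. So, using part (b) of the lemma, we can take $n_j$ so large that for all $f\in\F_j\cup\{k_D\}$:
\begin{enumerate}[(i)]
\item $\|\Theta_{\lambda_j}(m_l)(f)-\lambda_j(f)\|_\infty\le2^{-j-2}$ for all $l\ge n_j$;
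\item $|(g\lambda_j)(f)-\lambda_j^{t(g)}(f)|\le2^{-j}$ for all $g\in C_j$.
\end{enumerate}
We also require $\lambda_1(k)\ge1/2$ on $D$. By (i), $\lambda_j(f)$ converges uniformly for $f\in\F$, and hence for all $f\in C_c(\G)$. The limit is a system $\lambda_D$ with $\lambda_D(k)\ge1/4$ on $D$, and it is invariant by (ii).

Let $D$ run through an exhaustion of $M$, and add up the systems $\lambda_D$ with positive coefficients decreasing fast enough. We obtain an invariant system $\lambda$ with $\lambda(k)>0$ everywhere. Finally, take a full system $\nu$ and set
\[ \tilde\lambda^x(f)=\int(g\nu)(k_gf)\,\d\lambda^x(g). \]
This is again an invariant system. Let $f\ge0$ and $f(h)>0$ for some $h\in\G^x$. The integrand is positive wherever $k_g(h)>0$, and $\int k_g(h)\,\d\lambda^x(g)=\lambda^{s(h)}(k)>0$. So $\tilde\lambda$ is full.
\end{proof}

\section{The Gleason--Yamabe theorem for groupoids}
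\label{sec:GY}

In this section we prove Theorem~\ref{thm:GY}. We fix a Haar system $\lambda$, a unit $x_0$, and a neighborhood $W$ of $x_0$ in $\G$.

\subsection{The regular representation}

Choose $u\in C_c^+(\G)$ with $u(x_0)>0$ and with support so small that
\[ C:=\supp(u)\cdot\supp(u)^{-1}\subset W. \]
Then $C$ is a compact neighborhood of $x_0$. Let $U=\{x:\lambda^x(u^2)>0\}$, an open neighborhood of $x_0$ in $M$, and let $Z=s^{-1}(U)$ and $Z^x=Z\cap\G^x$.

\begin{lemma}
\label{lem:Phi}
There is a separable real Hilbert space $E$ and a continuous map $\Phi$ from $Z$ to its unit sphere such that:
\begin{enumerate}[(a)]
\item for $g,h\in Z^x$, the product $\langle\Phi(g),\Phi(h)\rangle$ depends only on $g^{-1}h$, and vanishes unless $g^{-1}h\in C$;
\item the closed span $E^x$ of $\Phi(Z^x)$ has infinite codimension, for every $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Kasparov's stabilization theorem \cite{Kasparov} says that a countably generated Hilbert $C_0(M)$-module is a direct summand of $C_0(M,\ell^2)$. Apply it to the completion of $C_c(\G,\mathbb C)$ for the inner product $\lambda(\bar ff')$. We obtain linear isometries $\iota_x:L^2(\G^x,\lambda^x)\to\ell^2$ such that $\iota_x(f)$ is continuous in $x$ for each $f\in C_c(\G)$. Regard $\ell^2$ as a real Hilbert space, and as the first summand of $E=\ell^2\oplus\ell^2$. Then
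\[ \Phi(g)=\iota_{t(g)}(u_g)\big/\sqrt{\lambda^{s(g)}(u^2)} \]
is continuous by (T), and (a) follows from the invariance of $\lambda$.
\end{proof}

By (a), each $\gamma\in\G$ defines an isometry of $E^{s(\gamma)}$ onto $E^{t(\gamma)}$ which sends $\Phi(g)$ to $\Phi(\gamma g)$. This is an action of $\G$ on $\{(x,v):v\in E^x\}\subset M\times E$. It is continuous: approximate $v$ by a finite combination of vectors $\Phi(g_i)$, and move the $g_i$ to nearby fibers using (O). By (b), each $\gamma$ extends to an orthogonal transformation of $E$. We will not need any compatibility between these extensions.

\subsection{A non-linear integral equation}

By (O), the set
\[ \Omega=\big\{(x,v)\in M\times E\ :\ \|v-\Phi(g_0)\|<\tfrac12\ \text{ for some }g_0\in Z^x\big\} \]
is open. We will say that such a $g_0$ is \emph{close} to $v$. Let $F:\R\to\R$ be a smooth function with $F=0$ on $(-\infty,\frac78]$ and $F'>0$ on $(\frac78,\infty)$. Let $\chi\in C_c^+(U)$ be positive at $x_0$, and let $\mu$ be the invariant system $(\chi\circ s)\lambda$. We define $J:\Omega\to\R$ by
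\[ J(x,v)=\int F(\langle v,\Phi(g)\rangle)\,\d\mu^x(g). \]
If $g_0$ is close to $v$ and $\langle v,\Phi(g)\rangle\ge\frac78$, then $\langle\Phi(g_0),\Phi(g)\rangle>0$. Hence:
\begin{equation}
\label{eq:support}
\text{if $g_0$ is close to $v$, the integrand is supported in }g_0C.
\end{equation}
By (O), this support stays in a fixed compact set when $(x,v)$ varies slightly. So we can differentiate under the integral, and $J$ is of class $C^{0,\infty}$. Its gradient and Hessian in $v$ are
\begin{align*}
R(x,v)&=\int F'(\langle v,\Phi(g)\rangle)\,\Phi(g)\,\d\mu^x(g),\\
A(x,v)&=\int F''(\langle v,\Phi(g)\rangle)\,\langle\,\cdot\,,\Phi(g)\rangle\,\Phi(g)\,\d\mu^x(g).
\end{align*}
Note that $R(x,v)\in E^x$, and that $A(x,v)$ is a \emph{compact} self-adjoint operator with range in $E^x$. Any orthogonal extension of $\gamma\in\G$ preserves $\Omega$ and $J$, so it intertwines the maps $R$ and $A$ over $s(\gamma)$ with those over $t(\gamma)$.

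\begin{lemma}
\label{lem:solution}
If $\chi$ has small enough support, there are $v_0$ and $c>0$ such that $(x_0,v_0)\in\Omega$ and $R(x_0,v_0)=cv_0$.
\end{lemma}

\begin{proof}
Let $K=\G_{x_0}$. The set $Q=(C^2\cap\G^{x_0})\setminus K\cdot\Int(C)$ is compact and misses $K$, so $x_0\notin s(Q)$. Assume that $\supp\chi$ is disjoint from $s(Q)$, and put
\[ Y=\{g\in KC:s(g)\in\supp\chi\}\subset Z^{x_0}. \]
This closed set is $K$-invariant, and the choice of $\chi$ ensures that
\begin{equation}
\label{eq:cluster}
g_0\in Y,\quad g\in g_0C,\quad s(g)\in\supp\chi\quad\Longrightarrow\quad g\in Y.
\end{equation}
(If $\G$ is a group, then $Y=\G$.) On the closed unit ball of $E^{x_0}$, consider the $K$-invariant function
\[ J_0(v)=\int_YF(\langle v,\Phi(g)\rangle)\,\d\mu^{x_0}(g). \]
It is positive at $\Phi(x_0)$, since $\lambda$ is full. If $J_0(v)>0$, then $\langle v,\Phi(g_0)\rangle>\frac78$ for some $g_0\in Y$. So $\|v-\Phi(g_0)\|^2<\frac14$, and $g_0$ is close to $v$.

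Take a maximizing sequence $v_n$ for $J_0$. After translating by $K$, some element of $C$ is close to $v_n$. By \eqref{eq:support}, all the integrands are then supported in $C^2$. A subsequence converges weakly to some $v_0$, and by dominated convergence $J_0$ attains its maximum at $v_0$. In particular $J_0(v_0)>0$, so $(x_0,v_0)\in\Omega$. By \eqref{eq:support} and \eqref{eq:cluster}, $J_0$ agrees with $J(x_0,\cdot)$ near $v_0$. Its gradient $R(x_0,v_0)$ lies in $E^{x_0}$ and satisfies $\langle R(x_0,v_0),v_0\rangle>0$. At a maximum over the ball, this forces $R(x_0,v_0)$ to be a positive multiple of $v_0$.
\end{proof}

We fix such a $\chi$ and replace $F$ by $F/c$, so that $R(x_0,v_0)=v_0$.

\subsection{Reduction to finite dimensions}

The solutions of $v=R(x,v)$ need not form a manifold, and need not persist when $x$ varies. So we discard finitely many of the equations, in an invariant way.

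Choose $a\in(0,1)$ outside the spectrum of $A(x_0,v_0)$. Let $\Omega_a\subset\Omega$ be the open set where $a$ is not in the spectrum of $A$. On $\Omega_a$, let $\Pi(x,v)$ be the spectral projection of $A(x,v)$ for the interval $(a,\infty)$. It has finite rank, its range lies in $E^x$, and it is of class $C^{0,\infty}$, being locally a contour integral of the resolvent. We set
\begin{equation}
\label{eq:Psi}
\Psi(x,v)=\big(1-\Pi(x,v)\big)\big(v-R(x,v)\big).
\end{equation}
Since $\Pi\Psi=0$, at a zero of $\Psi$ the derivative $D_v\Psi$ takes values in $\Ker\Pi$. We call the zero \emph{regular} if $D_v\Psi$ restricts to an automorphism of $\Ker\Pi$. Let $N\subset\Omega_a$ be the set of regular zeros.

\begin{proof}[Proof of Theorem~\ref{thm:GY}]
\emph{Step 1: $N^{x_0}$ is not empty.} The point $(x_0,v_0)$ is a zero of $v-R$, so there $D_v\Psi=(1-\Pi)(1-A)$. This is invertible on $\Ker\Pi$, where the spectrum of $A$ lies below $a<1$.

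\emph{Step 2: $N$ is a continuous family of manifolds.} Let $\Pi_1$ be the value of $\Pi$ at a point of $N$. Near this point $\|\Pi-\Pi_1\|<1$, so $1-\Pi_1$ maps $\Ker\Pi$ isomorphically onto $\Ker\Pi_1$. Thus $\Psi=0$ is equivalent to $(1-\Pi_1)\Psi=0$. By the implicit function theorem, the nearby zeros form the graph
\[ v(x,\xi)=\xi+\eta(x,\xi) \]
of a $C^{0,\infty}$ map $\eta$ from an open subset of $M\times\im\Pi_1$ to $\Ker\Pi_1$. These zeros are regular, since invertibility is an open condition. The maps $(x,v)\mapsto(x,\Pi_1v)$ form an atlas, and the fibers $N^x$ inherit a Riemannian metric from $E$.

\emph{Step 3: $\G$ acts smoothly and by isometries.} If $(x,v)\in N$, then $v=R+\Pi(v-R)$ lies in $E^x$. The definition of $N^x$ is preserved by the orthogonal extensions of elements of $\G$, so $\G$ acts on $N$ by isometries. In a chart as above, all derivatives $\partial_\xi^\alpha v(x,\xi)$ lie in $E^x$. Since $\gamma$ acts linearly,
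\[ \partial_\xi^\alpha\big(\gamma\cdot v(s(\gamma),\xi)\big)=\gamma\cdot\partial_\xi^\alpha v(s(\gamma),\xi), \]
and this is continuous in $(\gamma,\xi)$. So the action is smooth.

\emph{Step 4: the action is proper, with small stabilizers.} If $g$ is close to $v$ and $g'$ is close to $\gamma v$, then $\|\Phi(\gamma g)-\Phi(g')\|<1$. By Lemma~\ref{lem:Phi}(a),
\[ \gamma\in g'Cg^{-1}. \]
When $v$ and $\gamma v$ vary in small open sets, we can keep $g$ and $g'$ in compact sets, by (O). So the action is proper. Taking $\gamma v=v$ and $g'=g$, we see that $g^{-1}\gamma g\in C\subset W$ for all $\gamma$ in the stabilizer of $v$.
\end{proof}

\subsection{The case of groups}

When $M$ is a point, we recover the classical theorem.

\begin{corollary}[Gleason--Yamabe]
\label{cor:groups}
Let $K$ be a second countable locally compact group and $W$ a neighborhood of the unit. There is an open subgroup $K'$ and a compact normal subgroup $S$ of $K'$, contained in $W$, such that $K'/S$ is a Lie group.
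\end{corollary}

\begin{proof}
Take $N$ as in Theorem~\ref{thm:GY}. After translating, some $n\in N$ has stabilizer contained in $W$. Let $N_0$ be the component of $n$ and let $K'$ be the open subgroup preserving it. The isometry group of $N_0$ is a Lie group, by the Myers--Steenrod theorem \cite{MS}. The homomorphism from $K'$ to this group is continuous and proper, because the action is. So its kernel $S\subset W$ is compact, and $K'/S$ is isomorphic to a closed subgroup of a Lie group.
\end{proof}

\section{Smoothness of groupoids with no small subgroups}
\label{sec:smooth}

\subsection{Proof of the main theorem}

Quotient maps by $\G$ have no local sections in general, so the following lemma requires an argument. We use the Haar system to produce invariant coordinates.

\begin{lemma}
\label{lem:gauge}
Suppose that $\G$ acts smoothly, freely and properly on a continuous family of manifolds $q:N\to M$, with $q$ onto. Then the gauge groupoid is a continuous family groupoid, whose target fibers are diffeomorphic to the fibers of $q$.
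\end{lemma}

\begin{proof}
Since the action is free and proper:
\begin{equation}
\label{eq:free}
n_i\to n,\quad g_in_i\to n\quad\Longrightarrow\quad g_i\to q(n).
\end{equation}
Fix $(n_0,n_0')\in N\times_MN$. Let $\xi:N\to\R^d$ be a compactly supported $C^{0,\infty}$ map which gives fiber coordinates near $n_0'$, and let $\beta\in C_c^+(N)$ be positive at $n_0$. The map
\[ \zeta(n,n')=\int\beta(g^{-1}n)\,\xi(g^{-1}n')\,\d\lambda^{q(n)}(g) \]
is $\G$-invariant on $N\times_MN$, and it is $C^{0,\infty}$ with parameter $n$. If $\supp\beta$ is small, then by \eqref{eq:free} only arrows near the unit contribute to $\zeta(n_0,\cdot)$. Its derivative at $n_0'$ is then, up to a positive factor, close to that of $\xi$, and so it is invertible. Hence $(n,n')\mapsto(n,\zeta(n,n'))$ is a homeomorphism from a neighborhood $O$ of $(n_0,n_0')$ onto an open subset of $N\times\R^d$.

By \eqref{eq:free}, there is a smaller neighborhood $O'$ such that $(gn,gn')\in O$ whenever $(n,n')\in O'$ and $gn$ lies in the first projection of $O'$. It follows that
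\[ [n,n']\mapsto\big([n],\zeta(n,n')\big) \]
is injective on the image of $O'$. This map is continuous and open, because the quotient maps are. We take it as a chart.

Left multiplication by $[n_2,n_1]$ sends $[n_1,n']$ to $[n_2,n']$. In two charts $\zeta_1$ and $\zeta_2$, it is therefore given by $\zeta_2(n_2,\cdot)\circ\zeta_1(n_1,\cdot)^{-1}$. This is $C^{0,\infty}$ with parameter $(n_2,n_1)$, and depends only on the class $[n_2,n_1]$. As the quotient map is open, it is $C^{0,\infty}$ with parameter $[n_2,n_1]$. Taking $n_1=n_2$ shows that the charts are compatible, and the general case shows that left multiplication is smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One implication is Proposition~\ref{prop:easy}. For the other, assume that $\G$ has no small subgroups. Apply Theorem~\ref{thm:GY} at each unit, with a neighborhood $W$ containing no non-trivial subgroup. The resulting actions are free. The images of the families form an open cover of $M$, so countably many of them cover $M$. Their disjoint union $N$ satisfies the assumptions of Lemma~\ref{lem:gauge}, and it is a Morita equivalence between $\G$ and its gauge groupoid.
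\end{proof}

\subsection{The dimension of the fibers}

The family built in Section~\ref{sec:GY} may have large dimension, but it can be cut down to the smallest possible size.

\begin{proposition}
\label{prop:dimension}
Let $\G$ be a locally compact groupoid with no small subgroups, and let $x\in M$. Then $\G$ acts smoothly, freely and properly on a continuous family of manifolds of constant dimension $\dim\G_x$, with non-empty fiber over $x$.
\end{proposition}

\begin{proof}
Start with a free action on a family $N$ as in Theorem~\ref{thm:GY}, and a point $n_0\in N^x$. We may assume that $N$ has constant dimension $d$. The group $K=\G_x$ is a Lie group, of dimension $e$ say, by Corollary~\ref{cor:groups}. Being continuous and isometric, its action on $N^x$ is smooth. The slice theorem gives a $K$-invariant submersion $\zeta_0$ from a neighborhood of $Kn_0$ in $N^x$ to $\R^{d-e}$, with $\zeta_0(n_0)=0$. Multiply $\zeta_0$ by a bump function at $n_0$ and extend it to a compactly supported $C^{0,\infty}$ map $\xi:N\to\R^{d-e}$. The average of $\xi|_{N^x}$ over $K$ is a submersion at $n_0$.

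Choose $\chi_j\in C_c^+(M)$, positive at $x$, with supports shrinking to $x$. The measures $(\chi_j\circ s)\lambda^x$ are $K$-invariant. Normalize them so that a fixed $u\in C_c^+(\G)$ with $u(x)>0$ has integral $1$. Inside any compact set, their supports are eventually covered by a fixed finite number of $K$-translates of $\{u>u(x)/2\}$. So they are bounded on compact sets, and every limit point is a normalized invariant measure on $K$. Thus they converge to a Haar measure of $K$. Hence, for large $j$, the $\G$-invariant $C^{0,\infty}$ map
\[ \zeta(n)=\int\chi_j(s(g))\,\xi(g^{-1}n)\,\d\lambda^{q(n)}(g) \]
is a fiberwise submersion at $n_0$. The points where $\zeta=\zeta(n_0)$ and $\zeta$ is a fiberwise submersion form the required family.
\end{proof}

For Lie groupoids, the last statement in the next corollary is due to Crainic and Moerdijk \cite{CM}.

\begin{corollary}
If a locally compact groupoid $\G$ has no small subgroups, then $x\mapsto\dim\G_x$ is upper semicontinuous. A locally compact groupoid is Morita equivalent to an \'etale groupoid if and only if it has discrete isotropy groups and no small subgroups.
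\end{corollary}

\begin{proof}
For $y$ near $x$, the group $\G_y$ acts freely on a non-empty manifold of dimension $\dim\G_x$. If all isotropy groups are discrete, use families of dimension zero in the proof of Theorem~\ref{thm:main}. The gauge groupoid is then \'etale. The converse follows from Proposition~\ref{prop:easy}, since Morita equivalence preserves isotropy groups.
\end{proof}

\subsection{Locally Euclidean groupoids}

We say that $t$ is a \emph{topological submersion} if every arrow has a neighborhood which is homeomorphic, over $M$, to an open subset of $M\times\R^d$. The Hilbert--Smith theorem \cite{HS} states that a second countable locally compact group acting faithfully and continuously on a connected topological manifold is a Lie group. The rest of the following proof is a version of Newman's argument \cite{Newman}.

\begin{proof}[Proof of Corollary~\ref{cor:euclidean}]
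By Theorem~\ref{thm:main}, it is enough to exclude non-trivial subgroups $S_n\subset\G_{x_n}$ shrinking to a unit $x$. Taking closures, we may assume that they are compact. Choose a chart around $x$ in which $x$ has coordinate $0$ and the nearby fibers contain the ball of radius $3$ in $\R^d$. For large $n$, every element of $S_n$ moves each point of the ball of radius $2$ in $\G^{x_n}$ by less than $1/2$. The $S_n$-saturation $O$ of the open unit ball is then a connected open subset of the ball of radius $2$, on which $S_n$ acts freely. So $S_n$ is a compact Lie group, and it has a subgroup $\Gamma$ of prime order $p$.

Any map $O\to\R^d$ within distance $1/2$ of the identity has degree $1$ over the origin. This applies to each $\gamma\in\Gamma$, which therefore preserves orientation, and to the average $\xi\mapsto\frac1p\sum_\gamma\gamma\xi$. But the average factors through the $p$-fold covering of oriented manifolds $O\to O/\Gamma$. So its degree is a multiple of $p$, a contradiction.
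\end{proof}

\section{Small subgroups and integrability}
\label{sec:integrability}

We end by justifying the remark which motivated Theorem~\ref{thm:main}. Let $A\to M$ be a Lie algebroid, and let $\G(A)$ be the topological groupoid of $A$-paths modulo $A$-homotopy. We recall the following from \cite{CF}. The monodromy group $\mathcal N_x(A)$ consists of the elements $v$ in the center of the isotropy Lie algebra $\mathfrak g_x$ for which the constant $A$-path $v$ represents the unit. It is countable, since it embeds in a quotient of the second homotopy group of the orbit. The algebroid is integrable if and only if no sequence of non-zero elements $v_n\in\mathcal N_{x_n}(A)$ converges to a point of the zero section, and in that case $\G(A)$ is a Lie groupoid.

\begin{proposition}
A Lie algebroid $A$ is integrable if and only if $\G(A)$ has no small subgroups.
\end{proposition}

\begin{proof}
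A Lie groupoid has no small subgroups, by the local argument in Proposition~\ref{prop:easy}, which does not use the Hausdorff property. Conversely, if $A$ is not integrable, choose non-zero $v_n\in\mathcal N_{x_n}(A)$ converging to $0_x$. The classes of the constant paths $rv_n$, $r\in\R$, form a one-parameter subgroup of $\G(A)$. It is non-trivial, because $\mathcal N_{x_n}(A)$ is countable. It is periodic of period $1$, so it is the image of the segment $[0,1]v_n$. These subgroups shrink to the unit $x$.
\end{proof}

For a shrunk local Lie groupoid $G$ with Lie algebroid $A$, it is shown in \cite{FM} that $\AsCo(G)\simeq\G(A)$. So the associative completion is smooth precisely when it has no small subgroups, and the uniform discreteness of the associators is an instance of the condition in Theorem~\ref{thm:main}.

\end{document}
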